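\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\bT}{\mathbb T}\newcommand{\co}{\mathcal O}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fg}{\mathfrak g}\newcommand{\fl}{\mathfrak l}\newcommand{\fc}{\mathfrak c}
\newcommand{\fx}{\mathfrak x}\newcommand{\fA}{\mathfrak A}
\newcommand{\rb}{\overline r}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
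\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title{Ordinary parts of patched modules and\\ reducibility of Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $K/\Q_p$ be unramified and $p>n+1$. For an $n$-dimensional $p$-adic representation $r$ of $\Gal_K$, let $V(r)$ be the Banach representation of $\GL_n(K)$ obtained by patching. We prove that $V(r)$ has non-zero ordinary part along a parabolic subgroup $P$ exactly when $r$ has an invariant flag of type $P$, and we determine the central characters that occur. There is no restriction on the Levi factor of $P$, and no genericity or $p$-adic Hodge theoretic condition on $r$. The proof goes through an $R=\bT$ statement for the $P$-ordinary part of the patched module.
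\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a finite unramified extension of $\Q_p$, let $G=\GL_n(K)$, and let $E/\Q_p$ be a large finite extension. For $p\nmid 2n$, the patching construction of \cite{CEGGPS} attaches to every continuous $r:\Gal_K\to\GL_n(E)$ an admissible unitary Banach representation $V(r)$ of $G$. It also attaches an admissible smooth representation $V(\rb)$ to the reduction $\rb$. These depend a priori on global choices, and are the main candidates for a $p$-adic local Langlands correspondence. One expects of such a correspondence that parabolic induction reflects the reducibility of $r$, as it does for $\GL_2(\Q_p)$. We prove this for every $n$, in terms of Emerton's ordinary part functor $\Ord_P$.

Let $P=LU$ be the standard parabolic subgroup with $L=\GL_{n_1}(K)\times\cdots\times\GL_{n_k}(K)$. Let $Z_L$ be the centre of $L$, and put $s_i=n_1+\cdots+n_i$. A \emph{$P$-flag} of $r$ is a chain of subrepresentations $0=\cF_0\subset\cdots\subset\cF_k=r$ with $\dim\cF_i=s_i$. It defines a character of $Z_L=(K^\times)^k$:
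\begin{equation}\label{eta}
\eta_\cF(z_1,\dots,z_k)=\prod_{i=1}^k\big(\det(\cF_i/\cF_{i-1})\,\varepsilon^{c_i}\big)(z_i),\qquad c_i=\sum_{s_{i-1}<j\le s_i}(j-1),
\end{equation}
where $\varepsilon$ is the cyclotomic character. Our main result is the following (see Theorem \ref{main} for a slightly more general form).

\begin{theorem}\label{intro}
Suppose $p>n+1$. Let $r:\Gal_K\to\GL_n(E)$ be any continuous representation, and let $\eta:Z_L\to E^\times$ be a character. For all choices in the construction of $V(r)$, the following are equivalent.
\begin{enumerate}
\item The $\eta$-eigenspace of $\Ord_P(V(r))$ is non-zero.
\item $r\otimes_E\overline\Q_p$ has a $P$-flag $\cF$ with $\eta_\cF=\eta$.
\end{enumerate}
The same equivalence holds for $V(\rb)$ and the $P$-flags of $\rb\otimes\overline\F_p$.
\end{theorem}

\begin{corollary}\label{introcor}
The representation $r$ is absolutely irreducible if and only if $V(r)$ receives no non-zero map from the continuous induction of an admissible unitary Banach representation of a proper Levi subgroup. In general, $V(r)$ determines the set of pairs $(\dim r',\det r')$, where $r'$ runs through the subrepresentations of $r\otimes_E\overline\Q_p$.
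\end{corollary}

\noindent We comment on earlier work and on the assumptions. When $P$ is a Borel subgroup, results of this kind come from Hida theory; see \cite{Ger} and \cite{BH}. When $K=\Q_p$ and all $n_i\le2$, the ordinary part of completed cohomology was studied in \cite{BD} and \cite{Di}, under genericity conditions on $\rb$ and by means of the correspondence for $\GL_2(\Q_p)$. The implication $1\Rightarrow2$ is the easier one. A global form of it is conjectured in \cite{Di}, and is proved in \cite{BD}, \cite{Di} in generic cases. The main content of the theorem is $2\Rightarrow1$. To our knowledge, it was open for general $r$ as soon as $L$ has a factor other than $\GL_1(K)$ or $\GL_2(\Q_p)$.

Zariski density arguments, as used for $P=G$ in \cite{EP} and \cite{BIP2}, give faithfulness of a patched module. This is not enough here: the module is not finitely generated over the deformation ring, so a given fibre could still vanish. We need $K$ unramified in \S\ref{secdim}, where this difficulty is addressed. The bound on $p$ is used to exclude cycles of cyclotomic twists in $\rb$ (Hypothesis \ref{hyp}). We do not prove that $V(r)$ is independent of choices, and we say nothing about its subquotients.

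\medskip
\noindent Here is an outline of the proof. Let $M$ be the patched module, with patching variables $S_\infty$, and let $M_P$ be its $P$-ordinary part. It is projective over $S_\infty[[L_0]]$, where $L_0$ is the standard maximal compact subgroup of $L$. Its support lies in the image of the scheme $\cG$ of lifts of $\rb$ equipped with a $P$-flag. We want to show by counting dimensions that the support is a union of components. This is the strategy of \cite{Di} for blocks of size at most two over $\Q_p$, which builds on \cite{Pan}. There the count rests on Pa\v sk\=unas' finiteness theorems.

In place of those theorems we bound the Gelfand--Kirillov dimension of the closed fibre of $M_P$ (\S\ref{secdim}). The miracle flatness of \cite{GN} then yields a faithful \emph{finitely generated} quotient of $M_P$, so that all the fibres over its support are non-zero. It remains to show that the support contains every component of $\cG$. For this we prove that $\cG$ is normal, and we place a potentially diagonalizable point on each component using \cite{EG} (\S\ref{secgal}).

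The use of infinitesimal characters in families to bound dimensions is due to Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS1}, \cite{DPS2}. The idea that they give the sharp bound, through the symbols of Casimir operators at varying radii, is due to Sorgdrager \cite{So}, for $\GL_2$. The bound is an auxiliary result here, proved in the form that we need. We claim no priority for it, nor for the case $P=G$ of the theorem.

\subsection{Notation}

Throughout, $p$ is odd and $d=[K:\Q_p]$. We write $\co$, $\varpi$, $\F$ for the ring of integers, a uniformizer and the residue field of $E$. We assume that $E$ receives all embeddings $\sigma$ of $K$, and we enlarge it when convenient. Uniformizers correspond to geometric Frobenius elements, $\varepsilon$ has Hodge--Tate weight $1$, and $\beta(j)=\beta\otimes\varepsilon^j$. Pontryagin duals are denoted $(-)^\vee$.

We put $G_0=\GL_n(\co_K)$, $L_0=L\cap G_0$ and $U_0=U\cap G_0$. The opposite parabolic is $\overline P=L\overline U$. The dimensions of $P$ and $L$ are taken as algebraic groups over $K$. We set
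\[
b=d\sum_i n_i(n_i-1)/2.
\]
For a dominant weight $\lambda=(\lambda_{\sigma,1}\ge\cdots\ge\lambda_{\sigma,n})_\sigma$, let $V_\lambda$ be the irreducible algebraic representation of $G$ of highest weight $\lambda$. A crystalline representation has \emph{weight $\lambda$} if its $\sigma$-Hodge--Tate weights are $h_{\sigma,j}=\lambda_{\sigma,j}-j+1$. We call $\lambda$ \emph{$P$-regular} if $\lambda_{\sigma,s_i}>\lambda_{\sigma,s_i+1}$ for all $\sigma$ and all $0<i<k$.

\section{Galois deformations with a flag}\label{secgal}

We fix $\rb:\Gal_K\to\GL_n(\F)$. Let $R$ be its universal lifting ring, and $R^\lambda$ the crystalline quotient of weight $\lambda$. We assume the following.

\begin{hypothesis}\label{hyp}
There is no irreducible $\beta$ such that all the twists $\beta(j)$, $j\in\Z$, are constituents of $\rb\otimes\overline\F_p$.
\end{hypothesis}

This is automatic if $p>n+1$. Indeed, if $\beta$ has exactly $\ell$ distinct twists, then taking determinants in $\beta\cong\beta(\ell)$ gives $(p-1)\mid\ell\dim\beta$.

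\subsection{A system of quadrics}

\begin{lemma}\label{quad}
Let $W_0,\dots,W_m$ be finite-dimensional filtered vector spaces over an algebraically closed field. Let $\fq=\bigoplus_i\End_{\rm fil}(W_i)$ act by commutators on $\mathcal H=\bigoplus_{i<m}\mathcal H_i$, where $\mathcal H_i=\Hom_{\rm fil}(W_i,W_{i+1})$. For $e\ge2$, the scheme
\[
Y=\Big\{(X,C)\in\fq^e\times\mathcal H^e:\ \sum_{s=1}^eX_s\cdot C_s=0\Big\}
\]
is a normal complete intersection of codimension $\dim\mathcal H$.
\end{lemma}

\begin{proof}
Let $\Phi_X=\{\phi\in\mathcal H^*:X_s\phi=0\text{ for all }s\}$ and $D_j=\{X:\dim\Phi_X=j\}$. Over $D_0$, the scheme $Y$ is smooth of the expected dimension $e\dim\fq+(e-1)\dim\mathcal H$. For $j\ge1$, the part of $Y$ over $D_j$ has dimension $\dim I_j+(e-1)\dim\mathcal H$, where
\[
I_j=\{(X,\phi):X\in D_j,\ 0\ne\phi\in\Phi_X\}.
\]
We estimate $I=\bigcup I_j$ by projecting to $\phi$. The fibre over $\phi$ has codimension $e\,o(\phi)$ in $\fq^e$, where $o(\phi)=\dim\fq\phi$.

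Let $Q_i$ be the group of filtered automorphisms of $W_i$. The space $\mathcal H_i^*$ is a quotient of $\Hom(W_{i+1},W_i)$, so it has finitely many $Q_i\times Q_{i+1}$-orbits by the Bruhat decomposition. The stabilizers are unit groups of algebras, hence smooth. Stratify $\mathcal H^*$ by the products $O=\prod O_i$ of these orbits.

Let $\phi=(\phi_i)\in O$ have $\nu\geq 1$ non-zero components. The space $\fq\phi$ projects onto $\bigoplus_{i\text{ even}}T_{\phi_i}O_i$. It also contains each $\phi_i$: apply the element of $\fq$ which is $0$ on $W_0,\dots,W_i$ and $1$ on the other spaces. Hence
\[
o(\phi)\ge\sum_{i\text{ even}}\dim O_i+\#\{i\text{ odd}:\phi_i\ne0\}.
\]
Adding the same inequality with parities exchanged gives $2o(\phi)\ge\dim O+\nu$. If $\nu=1$, then $o(\phi)=\dim O$. So $e\,o(\phi)-\dim O\ge2$, unless $e=2$ and $\dim O=1$, in which case it equals $1$.

It follows that $Y$ is a complete intersection and is generically smooth. Singularities in codimension one can only come from the exceptional strata. For such a stratum, $O\cup\{0\}$ is a line on which $\fq$ acts by a character $\chi\ne0$, and the part of $I$ over $O$ is $(\ker\chi)^2\times O$. Over a dense open subset of $(\ker\chi)^2$, $Y$ is a vector bundle. It suffices to find a smooth point of $Y$ on this bundle.

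The weights of a maximal torus of $\prod Q_i$ on $\mathcal H^*$ have multiplicity one, and their differentials are pairwise non-proportional. So $0$ is a simple eigenvalue of a general $X_1\in\ker\chi$. Then $X_1\mathcal H=\ker\phi$ for $\phi\in O$, and there is $C_1\in\ker X_1$ with $\phi(C_1)\ne0$. At the point $(X,(C_1,0))$, the image of the differential of the equations contains $X_1\mathcal H+\fq C_1$. This is all of $\mathcal H$, because $\chi\ne0$. Serre's criterion gives the lemma.
\end{proof}

\subsection{Normality}

For $P=G$, the next result is a special case of the theorems of \cite{BIP1}.

\begin{proposition}\label{normal}
Suppose that $\rb$ takes values in $P(\F)$. The ring $R_P$ parametrizing its $P$-valued lifts is normal, and flat of relative dimension $(d+1)\dim P$ over $\co$.
\end{proposition}

\begin{proof}
We may assume that the constituents of $\rb$ are absolutely irreducible. Let $Z^1$ and $H^2$ be the cocycles and the second cohomology of $\Gal_K$ with values in ${\rm Lie}\,P$. Obstruction theory presents $R_P$ with $\dim Z^1$ variables and $\dim H^2$ relations. The difference of these numbers is $(d+1)\dim P$. Modulo $\varpi$ the relations have no linear terms, and up to sign their quadratic terms are the coordinates of $x\mapsto x\cup x\in H^2$.

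We use two standard facts about a complete noetherian local ring. It is normal if its associated graded ring is a normal domain. It is also normal if its quotient by a regular sequence is normal. It therefore suffices to show that $B=R_P/\varpi$ is normal of dimension $(d+1)\dim P$.

\medskip\noindent(a) Suppose $\rb$ is semisimple. Then $\rb=\bigoplus_\beta\beta\otimes W_\beta$, the flag comes from filtrations on the $W_\beta$, and
\[
H^i(\Gal_K,{\rm Lie}\,P)=\bigoplus_{\beta,\beta'}\Ext^i(\beta,\beta')\otimes\Hom_{\rm fil}(W_\beta,W_{\beta'}).
\]
By Tate duality, $\Ext^2(\beta,\beta')$ is a line if $\beta'\cong\beta(1)$ and is zero otherwise. By Hypothesis \ref{hyp}, the constituents split into maximal chains $\beta,\beta(1),\dots,\beta(m)$, none of which closes up. Along such a chain, $e=\dim\Ext^1(\beta,\beta)=d(\dim\beta)^2+1\ge2$.

Choose a subspace $Z'\subset Z^1$ mapping isomorphically onto the sum of the terms of $H^1$ with $\beta'=\beta$ or $\beta'=\beta(1)$. The Yoneda product pairs $\Ext^1(\beta,\beta(1))$ perfectly with $\Ext^1(\beta,\beta)$, and also with $\Ext^1(\beta(1),\beta(1))$. Choose dual bases, with suitable signs, successively along each chain. The equations $x\cup x=0$ on $Z'$ then define a product of schemes as in Lemma \ref{quad}.

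So the quadratic terms of the relations form a regular sequence on $Z'$, and cut out a normal cone. This cone is then the tangent cone of the quotient of $B$ by the linear forms vanishing on $Z'$. Hence that quotient is normal. Counting dimensions, the relations together with a basis of these linear forms make a regular sequence. The assertion on $B$ follows.

\medskip\noindent(b) In general, refine the flag to a composition series. This gives a cocharacter $\mu$ of $P$ such that $\rb_u=\mu(u)\rb\mu(u)^{-1}$ takes values in $P(\F[[u]])$ and has semisimple reduction $\rb_0$. Let $B_0$ be the ring of (a) for $\rb_0$.

Complete $B_0[[u]]$ at the kernel of the map to $\F[[u]]$ defined by $\rb_u$. The resulting local ring pro-represents the continuous $P$-valued lifts of $\rb_u$ to artinian $\F((u))$-algebras. Indeed, $\Gal_K$ is topologically finitely generated, so such a lift is defined over a finite local $\F[[u]]$-subalgebra with image $\F[[u]]$ in the residue field. In the same way, the completed local ring of $B[[u]]$ at $\fm_B[[u]]$ pro-represents the lifts of $\rb\otimes\F((u))$.

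Conjugation by $\mu(u)$ identifies these two rings. The first is normal of dimension $\dim B_0$, by excellence. The second is faithfully flat over $B$, of dimension $\dim B$. This proves the proposition.
\end{proof}

Let $\cG\to\Spec R$ be the projective scheme of $P$-flags of the universal lift. Its completed local ring at a closed point is a power series ring in $n^2-\dim P$ variables over a ring $R_P$ as above. Therefore:

\begin{corollary}\label{Gnormal}
The scheme $\cG$ is normal and $\co$-flat, and $\dim\cG\le1+n^2+d\dim P$.
\end{corollary}

Formula (\ref{eta}), applied to the universal flag, gives a character $Z_L\to\Gamma(\cG,\co_\cG)^\times$. Let $\cT$ be the $R$-algebra generated by its values. It is finite over $R$ and flat over $\co$. The map $\cG\to\Spec\cT$ is proper and dominant, hence surjective. So the points of $\cT$ with values in $\overline\Q_p$ or $\overline\F_p$ are exactly the pairs $(r,\eta_\cF)$.

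\subsection{Ordinary crystalline lifts}

Let $r$ be crystalline of $P$-regular weight $\lambda$. A $P$-flag of $r$ is \emph{ordinary} if each $\cF_i$ has Hodge--Tate weights $(h_{\sigma,j})_{j\le s_i}$. There is at most one such flag, since there are no non-zero maps between representations with disjoint sets of weights. Let $\varphi_1,\dots,\varphi_n$ be the eigenvalues of $\varphi^d$ on $D_{\rm cris}(r)$. For $I\subset\{1,\dots,n\}$, put
\[
a_I=p^{\sum_\sigma\sum_{j\le|I|}h_{\sigma,j}}\prod_{j\in I}\varphi_j.
\]

\begin{lemma}\label{wa}
All the $a_I$ are integral. The representation $r$ has an ordinary flag if and only if, for each $i$, some $a_{I_i}$ with $|I_i|=s_i$ is a unit. In that case the sets $I_i$ are unique and nested, and $a_{I_i}=(\det\cF_i)(p)$. Moreover $v_p(\varphi_{j'})-v_p(\varphi_j)\ge2d$ for $j\in I_i$ and $j'\notin I_i$.
\end{lemma}

\begin{proof}
Choose a $\varphi$-stable submodule of $D_{\rm cris}(r)$ with eigenvalues $(\varphi_j)_{j\in I}$. By weak admissibility $v_p(a_I)\ge0$. Equality holds exactly when this submodule is weakly admissible with filtration jumps $(-h_{\sigma,j})_{j\le|I|}$. In that case, with $s=|I|$, its eigenvalues have valuation at most $-\sum_\sigma h_{\sigma,s}$. Those of the quotient have valuation at least $-\sum_\sigma h_{\sigma,s+1}$. All the assertions follow.
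\end{proof}

We recall the lifting theorem \cite[Thm.~6.3.2]{EG}. Let $0\to\rb'\to\rb\to\overline\alpha\to0$ be exact, with $\overline\alpha$ irreducible. Let $\theta'$ and $\alpha$ be crystalline lifts of $\rb'$ and $\overline\alpha$ with distinct Hodge--Tate weights. Suppose that each $\sigma$-weight of $\theta'$ exceeds each $\sigma$-weight of $\alpha$ by at least $2$. Then the extension lifts, over $\overline\Z_p$, to a crystalline extension $0\to\theta''\to\theta\to\alpha\to0$, with $\theta''$ on the same component of the crystalline lifting ring as $\theta'$.

\begin{proposition}\label{lift}
Let $\mathcal C$ be a connected component of the scheme of $P$-flags of $\rb\otimes\overline\F_p$. Then $\rb$ has a potentially diagonalizable crystalline lift of $P$-regular weight, with an ordinary flag whose reduction lies in $\mathcal C$.
\end{proposition}

\begin{proof}
Refining a flag in $\mathcal C$ and shrinking $P$, we may assume that $\mathcal C$ contains a composition series. We argue by induction on its length. Let $\rb'$ be its last proper term, and $\overline\alpha=\rb/\rb'$.

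The representation $\overline\alpha$ is induced from a character of an unramified extension. Lifting this character gives a potentially diagonalizable crystalline lift $\alpha$, whose weights are distinct and as small as we wish. Take $\theta'$ from the induction hypothesis for $\rb'$, and apply the theorem just recalled. The lift $\theta$ is potentially diagonalizable because $\theta''$ and $\alpha$ are \cite[\S1.4]{BLGGT}. It remains to see that $\theta''$ has an ordinary flag, and that the flags of $\theta'$ and $\theta''$ reduce into the same connected component.

Let $Z$ be the component of the generic fibre of the crystalline lifting ring containing both points. We may assume that it is geometrically irreducible. In the scheme of flags over $Z$, the ordinary ones form an open and closed subscheme $Z'$, since Hodge--Tate weights are locally constant there. The map $Z'\to Z$ is proper and injective on geometric points.

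By Lemma \ref{wa}, its image is the locus where the functions $\sum_{|I|=s_i}a_I$ take unit values. Up to constants, these are coefficients of the characteristic polynomial of $\varphi^d$, so they are regular functions on $Z$ \cite{Ki}. The image is thus Zariski closed and contains a $p$-adic neighbourhood of $\theta'$. Hence it is all of $Z$, and $Z'$ is irreducible. The closure of $Z'$ in the integral scheme of flags is connected and proper over a complete local ring, so its closed fibre is connected. This remains true after enlarging $E$, which finishes the proof.
\end{proof}

\section{Ordinary parts of patched modules}

\subsection{Patched modules}\label{axioms}

By a \emph{patched module} for $\rb$ we mean the following data.
\begin{itemize}
\item[(M1)] A complete noetherian local flat $\co$-algebra $A$ with residue field $\F$ and with $A[1/p]$ regular; a geometrically irreducible component $\fc$ of $\Spec A[1/p]$; and a local map from a power series ring $S_\infty$ over $\co$ to $R_\infty=R\,\widehat\otimes_\co A$. We require
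\[
\dim S_\infty=\dim A+n^2+dn(n-1)/2.
\]
\item[(M2)] A compact $R_\infty$-module $M$ with a commuting action of $G$, which is finitely generated and projective over $S_\infty[[G_0]]$.
\end{itemize}
Let $\fm$ be the maximal ideal of $R_\infty$. For a point $y:R_\infty\to\co$ with kernel $\fp_y$ and associated lift $r_y$, put
\[
V_y=\Hom^{\rm cont}_\co(M/\fp_yM,E),\qquad V(\rb)=M^\vee[\fm].
\]
Fix algebraic $\co$-forms $V_\lambda^\circ$ of the $V_\lambda$. Put $M(\lambda)=\Hom_{G_0}(V_\lambda^\circ,M^\vee)^\vee$, a finite free $S_\infty$-module. We require two more properties.
\begin{itemize}
\item[(M3)] $R$ acts on $M(\lambda)$ through $R^\lambda$, and $M(\lambda)[1/p]$ is projective over the regular ring $(R^\lambda\widehat\otimes A)[1/p]$. The spherical Hecke algebra acts on $\Hom_{G_0}(V_\lambda,V_y)$ by the character attached to $r_y$ by the unramified local Langlands correspondence. We normalize it so that the operator of ${\rm diag}(p1_s,1_{n-s})$ acts by $p^{-ds(s-1)/2}\sum_{|I|=s}\prod_{j\in I}\varphi_j$.
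\item[(M4)] If a component $Z$ of $\Spec R^\lambda[1/p]$ contains a potentially diagonalizable point, then the support of $M(\lambda)$ contains $Z\times\fc$.
\end{itemize}

For $p\nmid2n$, the module $M_\infty$ of \cite{CEGGPS} is a patched module. Here $\fc$ is the component given by the chosen potentially diagonalizable lift at the auxiliary places above $p$. By definition, $V(r)$ is $V_y$ for a point $y$ over $r$ and over $\fc$. Properties (M1) and (M2) are in \cite[\S2]{CEGGPS}, and (M3) is \cite[Lem.~4.17, Lem.~4.18, Thm.~4.19]{CEGGPS}.

For (M4), the globalization of $\rb$ used there has adequate image and is potentially diagonalizably automorphic. By \cite[Thm.~A.4.1]{BLGG}, it has an automorphic lift, unramified away from $p$, on any prescribed potentially diagonalizable components above $p$. This gives a point of $Z\times\fc$ in the support of $M(\lambda)$, and (M3) gives the whole component.

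From now on, $M$ is any patched module.

\subsection{The ordinary part}

Let $t_i={\rm diag}(p1_{s_i},1_{n-s_i})$ and $t=t_1\cdots t_k$. For $z\in Z_L$ with $zU_0z^{-1}\subset U_0$, the operator $h_z=\sum_{u\in U_0/zU_0z^{-1}}uz$ acts on $U_0$-invariants.

We recall some facts from \cite{Em}. Let $W$ be a locally admissible torsion representation. Then $W^{U_0}$ is a union of finite submodules stable under the $h_z$, so the idempotent $\mathbf e=\lim_j h_t^{j!}$ is defined. One has $\Ord_PW=\mathbf eW^{U_0}$, with $z$ acting by $h_z$. This functor is left exact and preserves admissibility. For an admissible unitary Banach representation $V$ with unit ball $V^\circ$, one sets $\Ord_PV=(\varprojlim\Ord_P(V^\circ/\varpi^j))[1/p]$. This is right adjoint to continuous induction from $\overline P$.

Put $M_P=\Ord_P(M^\vee)^\vee$, and let $R_\infty[Z_L]$ act on it by transposition. The first assertion below is as in \cite[\S4]{BD}.

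\begin{lemma}\label{proj}
The module $M_P$ is finitely generated and projective over $S_\infty[[L_0]]$. Moreover
\[
\Ord_P(V_y)=\Hom_\co^{\rm cont}(M_P/\fp_yM_P,E),\qquad\Ord_P(V(\rb))=(M_P/\fm M_P)^\vee.
\]
\end{lemma}

\begin{proof}
The module $M^\vee$ is injective as a smooth representation of $L_0U_0$ over $S_\infty$. So $(M^\vee)^{U_0}$ and its direct summand $\Ord_P(M^\vee)$ are injective for $L_0$. By left exactness, $\Ord_P(M^\vee[J])$ is dual to $M_P/JM_P$ for every ideal $J$. Finite generation now follows from admissibility and Nakayama's lemma.

The $\co$-torsion of $M/\fp_yM$ has bounded exponent. So the inverse systems $V_y^\circ/\varpi^j$ and $M^\vee[\fp_y,\varpi^j]$ are pro-isomorphic. This gives the formula for $\Ord_P(V_y)$.
\end{proof}

\subsection{Classical vectors}

In this subsection $\lambda$ is $P$-regular. Write $V=V_\lambda^\circ$, and put $M_P(\lambda)=\Hom_{L_0}(V^U,M_P^\vee)^\vee$.

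\begin{lemma}\label{control}
The map $\Hom_{G_0}(V,M^\vee)\to\Hom_{L_0}(V^U,M_P^\vee)$ given by $f\mapsto\mathbf e\circ f|_{V^U}$ is surjective. Hence $M_P(\lambda)$ embeds $R_\infty$-linearly in $M(\lambda)$.
\end{lemma}

\begin{proof}
We may replace $M^\vee$ by $W=M^\vee[\fm^a]$, so that $Y=\Hom_{L_0}(V^U,\mathbf eW^{U_0})$ is finite. Let ${\rm pr}:V\to V^U$ be the projection along the other weight spaces. It is $L_0$-equivariant and $\overline U(\co_K)$-invariant. Put
\[
G_j=G_0\cap t^jG_0t^{-j}=\overline U(\co_K)\,L_0\,t^jU_0t^{-j}.
\]
For $j$ large, $t^jU_0t^{-j}$ acts trivially on $V/\varpi^a$, and $t^{-j}\overline U(\co_K)t^j$ fixes the image of every $g\in Y$. Then $t^j\circ g\circ{\rm pr}$ is $G_j$-equivariant. Its trace
\[
f_g(v)=\sum_{\kappa\in G_0/G_j}\kappa\,t^jg({\rm pr}(\kappa^{-1}v))
\]
lies in $\Hom_{G_0}(V,W)$. It suffices to show that the endomorphism $g\mapsto\mathbf e\circ f_g|_{V^U}$ of $Y$ is injective on $Y[\varpi]$.

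Let $g\in Y[\varpi]$ and $v\in V^U$. The cosets $\kappa$ which reduce modulo $p$ into $P\overline P$ are represented by $U_0/t^jU_0t^{-j}$. They contribute $h_t^jg(v)$. Any other $\kappa$ reduces into $Pw\overline P$, with $w$ a permutation not in $L$. In each weight of $V^U$, the entries of a block lie between the extreme entries of $\lambda$ in that block. By $P$-regularity these intervals are disjoint, so ${\rm pr}(w^{-1}V^U)=0$. Thus ${\rm pr}(\kappa^{-1}v)\in\varpi V^U$, and $\kappa$ contributes nothing. As $h_t$ is invertible on $\mathbf eW^{U_0}$, we are done.
\end{proof}

\begin{lemma}\label{classical}
Let $y$ be a point of the support of $M(\lambda)[1/p]$.

\noindent(1) Let $f\in\Hom_{G_0}(V_\lambda,V_y)$ and $v\in V_\lambda^U$, and suppose $\mathbf ef(v)\ne0$. Then $r_y$ has an ordinary flag $\cF$, and $Z_L$ acts on $\mathbf ef(v)\in\Ord_P(V_y)$ by $\eta_\cF$.

\noindent(2) If $r_y$ has an ordinary flag $\cF$, then $\eta_\cF$ occurs in $\Ord_P(V_y)$.
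\end{lemma}

\begin{proof}
A non-zero $f$ gives an embedding $\pi\otimes V_\lambda\hookrightarrow V_y$, where $\pi$ is smooth and generated by a spherical Hecke eigenvector. The semisimplification of $\pi$ is contained in that of the unramified principal series attached to $r_y$. Let $J\subset G_0$ be the parahoric subgroup attached to $P$.

The space $\pi^J$ is the space of $L_0$-invariants in the Jacquet module. For the full principal series, the geometric lemma gives it a filtration by lines, one for each chain $I_1\subset\cdots\subset I_k$ with $|I_i|=s_i$. On this line $h_{t_i}$ acts by $p^{-ds_i(s_i-1)/2}\prod_{j\in I_i}\varphi_j$. After tensoring with $V_\lambda^U$, it acts by $a_{I_i}$.

By Lemma \ref{wa}, at most one chain gives a unit eigenvalue of $h_t$, and there is one exactly when $r_y$ has an ordinary flag $\cF$. In that case $t_i$ acts by $(\det\cF_i)(p)=\eta_\cF(t_i)$. The group $Z_L\cap L_0$ acts through $\lambda$, which agrees with $\eta_\cF$ there. This proves (1).

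For (2), consider the irreducible spherical quotient $\pi_0$ of $\pi$. By Lemma \ref{wa}, eigenvalues $\varphi_j$ belonging to different graded pieces of $\cF$ never have ratio $p^{\pm d}$. By Zelevinsky's irreducibility criterion, $\pi_0$ is the full parabolic induction of the spherical representation of $L$ determined by the chain $(I_i)$. By Frobenius reciprocity the eigenvalues of this chain occur in $\pi_0^J$, hence in $\pi^J$.
\end{proof}

\begin{lemma}\label{dense}
The matrix coefficients of the representations $V_\lambda^U$, for $\lambda$ $P$-regular, span a dense subspace of the locally analytic functions on $L_0$. The same holds for continuous functions.
\end{lemma}

\begin{proof}
By Amice's theorem, the $\Q_p$-polynomial functions are dense. They are sums of matrix coefficients of algebraic representations of $L$. The characters $\psi_j=\prod_i{\rm Nm}_{K/\Q_p}(\det g_i)^{(k-i)(p-1)p^j}$ tend to $1$ in the locally analytic topology. Twisting by $\psi_j$ makes any given $L$-dominant weight dominant and $P$-regular once $j$ is large.
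\end{proof}

\begin{proposition}\label{factor}
The action of $R_\infty[Z_L]$ on $M_P$ factors through $\cT_\infty=\cT\otimes_RR_\infty$.
\end{proposition}

\begin{proof}
An element $x\in M_P$ and a vector $v\in(V_\lambda^\circ)^U$ define an element $x_v\in M_P(\lambda)$. By Lemmas \ref{proj} and \ref{dense}, $x=0$ if all the $x_v$ vanish. By Lemma \ref{control} and (M3), $x_v=0$ if its image vanishes in the fibre of $M(\lambda)[1/p]$ at each closed point.

Thus the vectors $\mathbf ef(v)$ of Lemma \ref{classical}, taken over all finite extensions of $E$, separate the points of $M_P$. Each of them is an eigenvector whose system of eigenvalues is a point of $\cT_\infty$. So the kernel of $R_\infty[Z_L]\to\cT_\infty$ kills $M_P$.
\end{proof}

\section{The dimension of the closed fibre}\label{secdim}

Let $H=\prod_i(1+pM_{n_i}(\co_K))$, a uniform open subgroup of $L_0$. The graded ring of $\F[[H]]$ for its maximal ideal is a polynomial ring $\F[X]$ in $d\dim L$ variables. The \emph{dimension} of a finitely generated $\F[[H]]$-module is the dimension of the support of its graded module. In this section we prove:

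\begin{theorem}\label{GK}
The $\F[[H]]$-module $M_P/\fm M_P$ has dimension at most $b$.
\end{theorem}

\subsection{Nilpotent pencils}

We work over $\overline\F_p$. The next lemma is a variant of the isotropy of the global nilpotent cone \cite{Gi}.

\begin{lemma}\label{pencil}
Let $O,O'$ be nilpotent orbits in $\fg=\mathfrak{gl}_m$, and let $y\in O'$. The set $Y$ of $x\in O$ such that $x+uy$ is nilpotent for all $u$ satisfies
\[
\dim Y\le\tfrac12m(m-1)+\tfrac12(\dim O-\dim O').
\]
\end{lemma}

\begin{proof}
Let $Y_1$ be an irreducible component of $Y$. Over the function field of $Y_1\times\mathbb P^1$, choose a complete flag for which $x+uy$ is strictly triangular. After shrinking $Y_1$, it extends to a morphism $\cF$ from $Y_1\times\mathbb P^1$ to the flag variety. The flag $\cF(x,\infty)$ lies in the Springer fibre of $y$, which has dimension $\frac12m(m-1)-\frac12\dim O'$ \cite{Sp}.

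It is therefore enough to show that $\dim Y_2\le\frac12\dim O$ for each irreducible subvariety $Y_2\subset Y_1$ on which $\cF(\cdot,\infty)$ is constant. Shrinking $Y_2$, we may assume that it is smooth. We may also assume that the relative position of $\cF(x,0)$ and the partial flag $(\ker x^i)_i$ is constant.

Fix $x\in Y_2$ and tangent vectors $v,v'\in\fg$ to $Y_2$. Let $\mathfrak b(u)$ be the Borel subalgebra of $\cF(x,u)$, and $\mathfrak n(u)$ its nilradical. The derivative of $\cF$ along $v$ is a section of the bundle $\fg/\mathfrak b(u)$ on $\mathbb P^1$, which vanishes at $\infty$. Let $a$ be a local lift of it to $\fg$, and define $a'$ in the same way from $v'$. Differentiating the condition $x+uy\in\mathfrak n(u)$ gives $v-[a,x+uy]\in\mathfrak n(u)$, and likewise for $v'$. Since $\mathfrak b(u)$ and $\mathfrak n(u)$ are orthogonal for the trace form, the function
\[
\omega(u)=\tr(av')-\tr(a'v)-\tr\big((x+uy)[a,a']\big)
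\]
does not depend on the lifts. So it is regular on $\mathbb A^1$. Near $\infty$ we can choose lifts vanishing at $\infty$, and then $\omega$ vanishes there too. Hence $\omega=0$.

Orbit maps for conjugacy classes, and for pairs of flags, are separable. So we can write $v=[c,x]$ and $v'=[c',x]$. Let $\fq$ be the stabilizer of $(\ker x^i)_i$. By constancy of the relative position, we can choose the values of $a,a'$ at $u=0$ so that $a-c$ and $a'-c'$ lie in $\fq$. Then
\[
0=\omega(0)=\tr(x[c,c'])-\tr(x[a-c,a'-c'])=\tr(x[c,c']),
\]
because $x$ lies in the nilradical of $\fq$. So $T_xY_2$ is isotropic for the symplectic form on $T_xO$.
\end{proof}

Let $\overline\fl=\big(\bigoplus_iM_{n_i}(\co_K/p)\big)\otimes_{\F_p}\overline\F_p$, and let $F$ be the Frobenius for this $\F_p$-structure. Because $K$ is unramified, $\overline\fl$ is the Lie algebra of a product $\mathbf L$ of general linear groups. The flag variety of $\mathbf L$ has dimension $b$.

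\begin{corollary}\label{frob}
The set $\Sigma$ of $x\in\overline\fl$ such that $x+uF(x)$ is nilpotent for all $u$ has dimension at most $b$.
\end{corollary}

\begin{proof}
There are finitely many nilpotent orbits, so consider $\Sigma\cap O$ with $O=\mathbf L\cdot x_0$. Put $y=F(x_0)$, whose orbit has the same dimension as $O$. By Lemma \ref{pencil}, applied to each factor, the corresponding set $Y\subset O$ has dimension at most $b$. Now $g\cdot x_0\in\Sigma$ if and only if $F(g)^{-1}g\cdot x_0\in Y$. The Lang map $g\mapsto F(g)^{-1}g$ has finite fibres, so $\dim(\Sigma\cap O)\le\dim Y$.
\end{proof}

\subsection{Infinitesimal characters}

Choose a surjection $\co[[\xi]]=\co[[\xi_1,\dots,\xi_m]]\to R_\infty$, with the variables $\xi_1,\dots,\xi_h$ of $S_\infty$ among the $\xi_i$. Put
\[
\Gamma=\Z_p^m\times H,\qquad\fA=\co[[\Gamma]]=\co[[\xi]][[H]].
\]
The distribution algebra $D(\Gamma)$ contains the ring $\mathcal R$ of rigid functions on the open unit polydisc in the $\xi_i$. It also contains the enveloping algebra of $\fl={\rm Lie}(H)\otimes_{\Q_p}E$. Both $\mathcal R$ and the centre $Z(\fl)$ of that enveloping algebra are central in $D(\Gamma)$. The following argument is that of \cite{DPS1}.

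\begin{lemma}\label{inf}
For each $\Delta\in Z(\fl)$, there is an element $\theta=\Delta^\nu+\sum_{i<\nu}a_i\Delta^i$, with $a_i\in\mathcal R$, which kills $D(\Gamma)\otimes_\fA M_P$.
\end{lemma}

\begin{proof}
This module is dual to the space $\Pi^{\rm an}$ of $\Gamma$-analytic vectors in $\Pi=\Hom^{\rm cont}_\co(M_P,E)$. By \cite[\S3.1]{BHS}, one gets the same topological vector space by taking analytic vectors for $\Z_p^h\times L_0$, since $M_P$ is already finitely generated over $S_\infty[[L_0]]$. By Lemma \ref{proj}, $\Pi^{\rm an}$ is a direct summand of a finite sum of copies of $C^{\rm an}(\Z_p^h\times L_0,E)$.

By Lemma \ref{dense}, a dense subspace is spanned by the finite-dimensional spaces which are eigenspaces for $\Z_p^h$ and are $V_\lambda^U$-isotypic for $L_0$, with $\lambda$ $P$-regular. By Lemma \ref{control}, $R$ acts on such a space through $R^\lambda$. So the $\sigma$-Sen polynomial of the universal lift acts on it as
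\[
\prod_j\big(T-(\lambda_{\sigma,j}-j+1)\big).
\]
The coefficients of the Sen polynomial are rigid functions, which we lift to $\mathcal R$. By the Harish-Chandra isomorphism, the coefficients of the displayed polynomial are the eigenvalues on $V_\lambda^U$ of fixed elements of $Z(\fl)$. Moreover $Z(\fl)$ is finite over the subalgebra that these elements generate. By density, this subalgebra acts on $\Pi^{\rm an}$ through $\mathcal R$. The lemma follows by duality.
\end{proof}

\subsection{Proof of Theorem \ref{GK}}

Step (1): valuations on $\fA$. Choose a $\Z_p$-basis $(\fx_i)$ of $\mathfrak h=\bigoplus_ipM_{n_i}(\co_K)$, and put $\mathbf b_i=\exp(\fx_i)-1\in\co[[H]]$. For rational numbers $c>0$ and $0<\gamma<1$, define
\[
v\Big(\sum a_{IJ}\xi^I\mathbf b^J\Big)=\min_{I,J}\big(v_p(a_{IJ})+c|I|+\gamma|J|\big).
\]
Let $\fA_v$ be the completion of $\fA[1/p]$ for $v$. It receives a map from $D(\Gamma)$. By \cite[Thm.~4.5]{ST}, with the central variables $\xi_i$ adjoined, $v$ is multiplicative and
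\[
\gr\fA_v=\F[\tau^{\pm1},\Xi,X]
\]
is commutative. Here $\tau$, $\Xi_i$, $X_i$ are the symbols of $\varpi$, $\xi_i$, $\mathbf b_i$.

\medskip\noindent Step (2): the graded module does not depend on $\gamma$. Let $N$ be the $\xi$-adic graded module of $M_P/\varpi$, a graded module over $\F[[H]][\Xi]$. Filter each of its homogeneous pieces by the powers of the maximal ideal of $\F[[H]]$, and let $Q$ be the associated bigraded $\F[\Xi,X]$-module. Then $Q/\Xi Q=\gr(M_P/\fm M_P)$. We claim that for some $c$ and all small $\gamma$, the module $\fA_v\otimes_\fA M_P$ has a filtration with
\begin{equation}\label{gr}
\gr(\fA_v\otimes_\fA M_P)\cong\F[\tau^{\pm1}]\otimes_\F Q.
\end{equation}

Choose an exact sequence $F_2\to F_1\to F_0\to Q\to0$ with $F_i$ finite free and bigraded. Lift it successively to exact sequences ending in $N$, in $M_P/\varpi$ and in $M_P$. This is the usual lifting of free resolutions from an associated graded module. It applies because the filtrations are complete (in each $\Xi$-degree, at the first stage) and $M_P$ has no $\varpi$-torsion. We obtain a complex $\widetilde F_\bullet$ of free $\fA$-modules.

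Each matrix entry of $\widetilde F_\bullet$ consists of a lift of the corresponding entry of $F_\bullet$, of a prescribed bidegree $(\alpha,\beta)$, together with terms $\varpi^a\xi^I\mathbf b^J$ for which $(a,|I|,|J|)>(0,\alpha,\beta)$ lexicographically. Let $B\ge1$ bound all the $|\alpha|$ and $|\beta|$. Choose $c$ with $c(B+1)<v_p(\varpi)$, and take any $\gamma<c/B$. Then each of the additional terms has valuation greater than $c\alpha+\gamma\beta$.

So, with the corresponding shifts, the graded complex of $\fA_v\otimes\widetilde F_\bullet$ is $\F[\tau^{\pm1}]\otimes F_\bullet$. It is exact in the middle, and $v$ is discrete. Hence the map $\fA_v\otimes\widetilde F_1\to\fA_v\otimes\widetilde F_0$ is strict. This proves (\ref{gr}).

\medskip\noindent Step (3): symbols. Keep $c$ fixed, and take $\gamma=1/(p^j(p-1))$ with $j$ large. In the series $\fx_i=\log(1+\mathbf b_i)$, exactly two terms have the least valuation, which is $\frac1{p-1}-j$. If $\rho$ denotes the symbol of $p$, the symbol of $\fx_i$ is
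\[
\rho^{-j-1}\big(X_i^{p^{j+1}}+\rho X_i^{p^j}\big).
\]

Using division by $p$ and the trace form, identify $\mathfrak h\otimes_{\Z_p}\co$ and its dual with $\bigoplus_{\sigma,i}M_{n_i}(\co)$. This identifies the space with coordinates $X_i$ with $\overline\fl$, and $F$ with the $p$-th power map on coordinates. Let $f\in{\rm Sym}(\mathfrak h\otimes\co)$ be a non-constant coefficient of the characteristic polynomial on one of the factors. Its symmetrization $\Delta\in Z(\fl)$ is $f(\fx)$ plus terms of lower degree.

Take $\theta$ as in Lemma \ref{inf}. The valuations of the $a_i$ do not depend on $j$, whereas $v(\fx_i)\to-\infty$. So for large $j$, the symbol of $\theta$ is a unit times
\[
\overline f\big(X^{p^{j+1}}+\rho X^{p^j}\big)^\nu.
\]
This symbol kills the module (\ref{gr}). Choose one $j$ that works for all the $f$.

Let $x\in\overline\fl$ be a point of the support of $Q/\Xi Q$. We may specialize $\rho$ to any $u\ne0$, and we find that $F^{j+1}(x)+uF^j(x)$ is nilpotent. Hence $F^j(x)\in\Sigma$. Since $F$ is finite, Corollary \ref{frob} finishes the proof.\qed

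\section{Supports and reducibility}

\subsection{A finite faithful quotient}

We recall the form of miracle flatness proved in \cite[Appendix~A]{GN}. It is stated there for congruence subgroups of ${\rm PGL}_n$, and the proofs apply to any uniform group. For a power series ring $S$ over $\co$ and a non-zero finitely generated $S[[H]]$-module $N$, put $\delta(N)=\dim S+\dim H-{\rm grade}(N)$. For $\F[[H]]$-modules, this is the dimension of \S\ref{secdim}.
\begin{itemize}
\item[(a)] Suppose $S\to S'$ is a local map of such rings, and $N$ is an $S'[[H]]$-module which is finitely generated over $S[[H]]$. Then $\delta(N)$ and the Cohen--Macaulay property are the same over both rings.
\item[(b)] One has $\delta(N/\fm_SN)\ge\delta(N)-\dim S$. If equality holds and $N$ is Cohen--Macaulay, then $N$ is flat over $S$.
\end{itemize}
Let $\bT$ be the image of $\cT_\infty$ in $\End(M_P)$.

\begin{proposition}\label{quot}
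The scheme $\Spec\bT$ is $\co$-flat, and is a union of irreducible components of $\Spec\cT_\infty$. There is a continuous surjection from $M_P$ onto a faithful finitely generated $\bT$-module.
\end{proposition}

\begin{proof}
We may assume $M_P\ne0$. By Lemma \ref{proj}, $M_P$ is Cohen--Macaulay with $\delta(M_P)=\dim S_\infty+d\dim L$. By Corollary \ref{Gnormal} and (M1),
\[
\dim\cT_\infty\le\dim A+n^2+d\dim P=\delta(M_P)-b.
\]
The image of $R_\infty$ in $\bT$ is $\co$-flat, and $\bT$ is finite over it. Choose a power series ring $S$ over $\co$ inside this image, over which it is finite. Then $M_P/\fm_SM_P$ has the same dimension as $M_P/\fm M_P$. By Theorem \ref{GK}, (a) and (b),
\[
b\ \ge\ \delta(M_P/\fm_SM_P)\ \ge\ \delta(M_P)-\dim S\ \ge\ \delta(M_P)-\dim\cT_\infty\ \ge\ b.
\]
Here (a) is applied to the maps $S_\infty\to\co[[\xi]]\leftarrow S$. So $\dim S=\dim\cT_\infty$, and $M_P$ is flat over $S$. Being compact, $M_P$ is then a product of copies of $S$.

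In particular $\bT$ is finite and torsion-free over $S$. All its components therefore have dimension $\dim\cT_\infty$, which proves the first assertion.

Each coordinate $\phi:M_P\to S$ gives a continuous $\bT$-linear map
\[
M_P\to\Hom_S(\bT,S),\qquad x\mapsto\big(a\mapsto\phi(ax)\big).
\]
These maps are jointly injective, so the annihilators of their images have zero intersection. Since $\bT$ embeds in the finite-dimensional algebra $\bT\otimes_S{\rm Frac}(S)$, finitely many of these annihilators already have zero intersection. The image of $M_P$ under the corresponding finitely many maps is the required quotient.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $K/\Q_p$ be unramified, with $p$ odd. Suppose that $\rb$ satisfies Hypothesis \ref{hyp}, and let $M$ be a patched module for $\rb$.

\noindent(1) Let $y$ be a point of $R_\infty[1/p]$ over $\fc$, and let $\eta$ be a character of $Z_L$. Then $\eta$ occurs in $\Ord_P(V_y)$ if and only if $\eta=\eta_\cF$ for a $P$-flag $\cF$ of $r_y\otimes\overline\Q_p$.

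\noindent(2) A character $\overline\eta$ of $Z_L$ occurs in $\Ord_P(V(\rb))$ if and only if $\overline\eta=\eta_\cF$ for a $P$-flag $\cF$ of $\rb\otimes\overline\F_p$.
\end{theorem}

\begin{proof}
Step (1). Let $\fp\subset R_\infty[Z_L]$ be the kernel of $(y,\eta)$, or of $(\fm,\overline\eta)$. By Lemma \ref{proj}, the eigenspace in question is the continuous dual of $M_P/\fp M_P$, with values in $E$ or in $\F$ respectively. If it is non-zero, then $\fp\in\Spec\bT$. Conversely, suppose $\fp\in\Spec\bT$. The quotient of Proposition \ref{quot} has a non-zero fibre at $\fp$ by Nakayama's lemma, so the eigenspace is non-zero.

We have $\Spec\bT\subset\Spec\cT_\infty$, and $\cG\to\Spec\cT$ is surjective. This proves both ``only if'' statements.

\medskip\noindent Step (2). Enlarge $E$ so that the residue fields of $\cT$ equal $\F$ and the components of $\Spec\cT[1/p]$ are geometrically irreducible. Let $\overline C$ be a component of $\Spec\cT$. Its completed product with the closure of $\fc$ is an irreducible closed subset $\overline C\times\overline\fc$ of $\Spec\cT_\infty$, by \cite[Lem.~3.3]{BLGHT}. By Step (1), it suffices to show that this subset lies in $\Spec\bT$.

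Choose an irreducible component $C$ of $\cG$ with image $\overline C$. By Corollary \ref{Gnormal}, $C$ is open and closed in $\cG$. By properness, it contains a connected component of the closed fibre. Proposition \ref{lift} then gives a point $(r,\cF)$ of $C$, with $r$ potentially diagonalizable and crystalline of $P$-regular weight, and with $\cF$ ordinary. Let $x=(r,\eta_\cF)$ be its image in $\Spec\cT$.

Any $P$-flag of $r$ with the same character $\eta_\cF$ is ordinary, as one sees from the Hodge--Tate weights of the determinants. Hence it equals $\cF$. So the fibre of $\cG$ over $x$ is a single point, and this point lies only on $C$. It follows that $\overline C$ is the only component of $\Spec\cT$ through $x$.

Let $a$ be a closed point of $\fc$. By (M4) and Lemma \ref{classical}(2), the point $(x,a)$ lies in $\Spec\bT$. By Proposition \ref{quot}, some component of $\Spec\cT_\infty$ through $(x,a)$ lies in $\Spec\bT$. Since $A[1/p]$ is regular, the only such component is $\overline C\times\overline\fc$. The theorem follows.
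\end{proof}

\begin{proof}[Proof of Theorem \ref{intro} and Corollary \ref{introcor}]
If $p>n+1$, then $p\nmid2n$ and Hypothesis \ref{hyp} holds. So Theorem \ref{main} applies to the module of \cite{CEGGPS}, which gives Theorem \ref{intro}.

The group $Z_L$ acts on $\Ord_P(V_y)$ through the finite $E$-algebra $(\cT_\infty/\fp_y)[1/p]$. So this space is non-zero exactly when some character occurs in it after enlarging $E$. The first assertion of the corollary now follows from the adjunction between induction and $\Ord_P$. The second follows by taking $P$ to be maximal or equal to $G$.
\end{proof}

\begin{remark}
When $P$ is the Borel subgroup, the theorem has the following meaning. For unitary characters $\chi_1,\dots,\chi_n$, there is a non-zero map
\[
\Ind_{\overline P}^G\big(\chi_1\otimes\chi_2\varepsilon\otimes\cdots\otimes\chi_n\varepsilon^{n-1}\big)\longrightarrow V(r)
\]
if and only if $r$ is a successive extension of $\chi_1,\dots,\chi_n$ in this order, with $\chi_1$ a subrepresentation. No condition is imposed on the ratios $\chi_i/\chi_j$.
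\end{remark}

\end{document}
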